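\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\type}{\tau}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Crowds Come Cheap: Optimal Online Oblivious Buy-at-Bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In online (uniform) buy-at-bulk network design, pairs of terminals arrive in an unknown metric and must be routed at once. Each edge costs its length times a concave function of its load. For $k$ unit demands, we give a deterministic algorithm whose routing is $O(\log k)$-competitive for all concave functions simultaneously. This is optimal. It answers a question of Gupta, Ravi, Talwar and Umboh, who obtained $O(\log^{2.5}k)$ for a single sink. For general pairs, the previous bound was $O(\log^2 k)$, using randomization, even when the function is known.

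We also consider demands of arbitrary size. If the function is known, the optimal ratio $O(\log k)$ is still attainable deterministically. If it is unknown, every algorithm has ratio $\Omega(\log^2k/(\log\log k)^2)$, even with randomization and a single sink.

Both algorithms rest on one geometric fact. The places where the demands are crowded cost only $O(1)$ times the optimum, summed over all distance scales, so a logarithmic overhead is affordable there.
\end{abstract}

\section{Introduction}

Uniform buy-at-bulk network design models routing with economies of scale. We are given a metric $d$ and a nondecreasing concave function $f$ with $f(0)=0$, and sending $x$ units over an edge $e$ costs $d(e)f(x)$. In the \emph{online} problem, $k$ requests $(s,t,w)$ arrive one at a time, and the $w$ units of demand must be assigned irrevocably to one $s$--$t$ path. The metric is not known in advance: a new terminal reveals only its distances to earlier ones. An algorithm is \emph{oblivious} if it does not know $f$ either. The problem contains online Steiner tree, so the competitive ratio is $\Omega(\log k)$~\cite{IW}.

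Gupta, Ravi, Talwar and Umboh~\cite{GRTU} studied the single-sink case with unit demands. They gave a deterministic $O(\log k)$-competitive algorithm for known $f$. In the oblivious setting they obtained $O(\log^2k)$ with randomization and $O(\log^{2.5}k)$ without, and asked whether $O(\log k)$ is possible. For general pairs, the best bound we know is the randomized $O(\log^2k)$ of Bartal, Fandina and Umboh~\cite{BFU}, recently recovered by Coester and Huang~\cite{CH}. Our main result achieves the optimal ratio for general pairs, deterministically and obliviously.

\begin{theorem}[Oblivious Buy-at-Bulk]\label{thm:obl}
There is a deterministic online algorithm for multi-commodity buy-at-bulk whose routing $P$ of $k$ unit demands satisfies
\[\cost_f(P)\le O(\log k)\OPT_f\qquad\text{for all concave $f$.}\]
For integer demands of total size $D$, the ratio is $O(\log D)$.
\end{theorem}

The algorithm runs in time polynomial in $D$ and the input size. When $f$ is known, the size of the demands does not matter.

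\begin{theorem}[Non-Oblivious Buy-at-Bulk]\label{thm:known}
For known $f$, there is a deterministic $O(\log k)$-competitive algorithm for online multi-commodity buy-at-bulk with $k$ requests of arbitrary integer demands.
\end{theorem}

One might hope for a common strengthening of these two theorems, but it is false.

\begin{theorem}[Lower Bound]\label{thm:lb}
For every randomized oblivious online algorithm and every large $k$, there are a single-sink instance with at most $k$ requests of integer demands and a concave $f$ such that
\[\E[\cost_f(P)]\ge\Omega\!\left(\frac{\log^2k}{(\log\log k)^2}\right)\OPT_f .\]
\end{theorem}

\subsection{Our Techniques}

As in~\cite{GRTU}, we reduce to rent-or-buy functions~\cite{GE}, assign types according to the amount of nearby demand, and route through spanners. The use of nearby demands as witnesses goes back to~\cite{AAB,Umboh}. In this approach one logarithm is lost by summing over distance scales. Further ones come from the stretch of the spanners and from keeping a separate network for each type.

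\paragraph{Crowds.}
A \emph{crowd} is a large constant number of well-separated heavy locations near a point. We show in \S\ref{sec:crowds} that crowded locations avoid the first loss: all scales together cost $O(1)\OPT$. The proof packs moats~\cite{AKR,GW}. A crowd has more moat width than diameter, so it can pay for the obstruction it causes at larger scales. Similar comparisons of length with diameter appear in Schul's work on the analyst's traveling salesman theorem~\cite{Schul} and in the analysis of light spanners~\cite{CW}.

\paragraph{The algorithms.}
Each waypoint has a constant budget of direct edges. A budget can run out only near a crowd, and only then do we use a spanner. This suffices when $f$ is known (\S\ref{sec:known}). The oblivious algorithm (\S\ref{sec:obl}) needs two more ideas. Away from crowds, all types share a constant number of \emph{hubs}. Near crowds, we can afford $O(\log k)$ edges per location, which is too few to join every pair of types. We therefore change type in short steps, and use a spanner that pays the logarithmic stretch once for a whole chain of steps (\S\ref{sec:spanner}). This spanner is a typed online variant of the constructions of Ben-Levy and Parter~\cite{BP} and Popova and Tzalik~\cite{PT}.

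\paragraph{The lower bound.}
The instance in \S\ref{sec:lb} refines a path recursively, as in~\cite{IW}, using high-girth graphs with many edge-disjoint paths, as in~\cite{BFU}. We choose the demands so that a threshold can isolate either one entire stage or one path from each stage.

\subsection{Other Related Work}

Offline, tree embeddings give an $O(\log k)$-approximation~\cite{AA,FRT}, and we know of nothing better for general pairs. For a single sink, one tree is an $O(1)$-approximation for all $f$~\cite{GP}. If an $n$-point metric is known in advance, there are oblivious online algorithms with ratio $O(\log n)$ using randomization~\cite{AA,FRT} and $O(\log^2n)$ without it~\cite{GHR}. Deterministic $O(\log k)$-competitive algorithms were known for the special cases of Steiner forest~\cite{BC} and rent-or-buy~\cite{Umboh}.

\section{Preliminaries}

Our routes use edges between terminals that have already arrived. The optimum may use any points of the metric. We allow routes to be walks, since removing loops only lowers the cost. Logarithms are base two, and $O(\log k)$ means $O(\log(k+1))$. We use the Moore bound~\cite{Bol}: a graph with $n$ vertices and girth more than $2\gamma$, for an integer $\gamma\ge1$, has at most $n^{1+1/\gamma}+n$ edges.

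We assume that we know an integer $L\ge2$ with $2k<2^L$ in \S\ref{sec:known}, and with $2D<2^L$ in \S\ref{sec:obl}. We prove ratio $O(L)$ in both cases. To remove the assumption, start with $L=2$. Whenever a new request violates the inequality, double $L$ until it holds and restart on the remaining requests. Costs are subadditive and the optimum is monotone, so the ratios of the phases add up to a geometric sum.

\subsection{Decomposition into rent-or-buy instances}

Write $f'(c)=f(c)-f(c-1)$, which is nonincreasing in $c$. Let $g_M(x)=\min\{x,M\}$ and $\OPT_M=\OPT_{g_M}$. Put $\alpha_M=f'(M)-f'(M+1)$ for $1\le M<2D$, and $\alpha_{2D}=f'(2D)$. For integers $1\le x\le 2D$,
\begin{equation}\label{eq:basis}
f(x)=\sum_M\alpha_Mg_M(x),\qquad f'(x)=\sum_{M\ge x}\alpha_M,\qquad\text{and hence}\qquad\sum_M\alpha_M\OPT_M\le\OPT_f.
\end{equation}
To bound the cost under $g_M$, we may split the routes into pieces and either \emph{rent} or \emph{buy} each piece. A rented piece costs its demand times its length. The bought pieces cost $M$ times the length of the union of their edges.

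\subsection{Tokens and colors}

A request $(s,t,w)$ with $s\neq t$ creates $w$ \emph{tokens} at $s$ and then $w$ tokens at $t$. The last token at each end is its \emph{head}. For each of these tokens $x$, put $\delta(x)=d(s,t)$. Let $r_j=2^j$ and $J=\lfloor\log d(s,t)\rfloor$. The tokens are \emph{active} at the scales $j=J-L,\dots,J$.

At each scale we color the active tokens by first fit: $c_j(x)$ is the least positive integer not given to an earlier active token within distance $r_j$ of $x$. Colors are at most $2D$, and a head has the largest color among the $w$ tokens at its end. At scale $j$ we have:
\begin{itemize}
\item[(C1)] Tokens of the same color are more than $r_j$ apart.
\item[(C2)] If $c_j(x)\ge c$, some token of color exactly $c$ is within distance $r_j$ of $x$.
\end{itemize}

\subsection{Anchors and links}\label{sec:links}

Each algorithm fixes thresholds $1=M_0<M_1<\cdots$. A color $c$ has \emph{type} $i$ if $M_i\le c<M_{i+1}$.

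When a head $x$ arrives, it chooses an \emph{anchor} at each of its active scales $j$. If some scale-$j$ anchor within distance $16r_j$ has type at least that of $c_j(x)$, then $x$ chooses such an anchor. Otherwise $x$ becomes a new scale-$j$ anchor, with the type of $c_j(x)$, and chooses itself. We write $\type(p)$ for the type of an anchor $p$. The rule gives:
\begin{itemize}
\item[(A)] If two scale-$j$ anchors are within distance $16r_j$, the later one has strictly larger type.
\end{itemize}
Each anchor also has a \emph{site}, which is a terminal within distance $4r_j$ of it, specified by the algorithm.

For a request with heads $x$ and $y$, consider the sequence
\[(x,J-L),\dots,(x,J),\ (y,J),\dots,(y,J-L).\]
Two consecutive entries form a \emph{link}, whose \emph{scale} is the larger of their two scales. We always name the two anchors of a link $p$ and $q$, with $\type(p)\le\type(q)$. The \emph{type} of the link is $\type(p)$, and the entry that chose $p$ is its \emph{low end}. The heads of a scale-$j$ link are less than $2r_j$ apart. So all points within $32r_j$ of these heads, including the anchors and their sites, are within $70r_j$ of each other.

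The route of the request passes through the sites of its anchors in order. Its first and last edges, between a head and a site of scale $J-L$, are \emph{access edges}. Each has length at most $20\cdot2^{-L}d(s,t)$. Since $f(w)d(s,t)\le\OPT_f$ and $2k<2^L$, all access edges together cost at most $20\OPT_f$. It remains to join the two sites of each link.

\section{Crowds}\label{sec:crowds}

Let $C=2^{17}$. A \emph{$c$-crowd of scale $j$} is a set of $C$ tokens with $c_j\ge c$ that are pairwise more than $4r_j$ apart. A crowd is within distance $\rho$ of a point if all its members are. Let $X_j(c,c')$ be the set of tokens $x$ with $c_j(x)=c$ that have a $c'$-crowd of scale $j-1$, $j$ or $j+1$ within distance $500r_j$. These notions refer to the complete input and are used only in the analysis.

The next two lemmas are our lower bounds on the optimum.

\begin{lemma}[All Tokens]\label{lem:all}
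$\sum_jr_j\sum_{x\text{ active at }j}f'(c_j(x))\le O(\log k)\OPT_f$.
\end{lemma}

\begin{lemma}[Crowded Tokens]\label{lem:crowd}
Let $\omega(c,c')\ge0$ satisfy $\sum_{c'}\omega(c,c')\le4f'(c)$ for all $c$, and $\sum_c\omega(c,c')\le4f'(c')$ for all $c'$. Then
\[\sum_jr_j\sum_{c,c'}\omega(c,c')\,|X_j(c,c')|\le O(1)\OPT_f.\]
\end{lemma}

\subsection{Analysis by moats}

Fix an optimal routing for $f$. Embed its finitely many points isometrically in a normed space, and draw its edges as segments. A \emph{moat} of a token $y$ is a region $\{z:d(y,z)\in A\}$, where $A\subseteq[0,\delta(y)]$ is a finite union of intervals. Its \emph{width} is the measure of $A$. The optimal route of $y$'s request runs from $y$ to a point at distance $\delta(y)$, so its length inside the moat is at least the width.

Now give weights to a collection of moats. An edge of load $\ell$ is used by requests with $2\ell$ tokens in total. Suppose that, at every point of every edge, the moats of these tokens that contain the point have total weight at most $\beta f(\ell)$. Integrating along the edges gives
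\begin{equation}\label{eq:dual}
\sum_{\text{moats}}\text{weight}\times\text{width}\le\beta\OPT_f.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:all}]
By \eqref{eq:basis} we may assume $f=g_M$. The sum is then $\sum_jr_j|S_j|$, where $S_j$ is the set of tokens with $c_j\le M$. Fix $j$ and give each token of $S_j$ the moat with $A=[0,r_j/2]$ and weight $1$. By (C1), a point lies in at most $M$ of these moats. Since $\min\{M,2\ell\}\le2g_M(\ell)$, inequality \eqref{eq:dual} gives $r_j|S_j|\le4\OPT_M$.

Let $u=\OPT_M/M$. The $O(\log k)$ scales with $u/k<r_j<2u$ contribute $O(\log k)\OPT_M$. There are at most $2k$ locations, so $|S_j|\le2kM$, and the scales with $r_j\le u/k$ contribute $O(\OPT_M)$.

Finally, the edges of load at least $M$ in the optimum have total length at most $u$. A request with $d(s,t)\ge2u$ therefore travels at least $d(s,t)/2$ on edges of smaller load, where the cost is linear. These requests thus satisfy $\sum w\,d(s,t)\le2\OPT_M$. Only they are active at scales with $r_j\ge2u$, and each contributes at most $4w\,d(s,t)$.
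\end{proof}

For crowded tokens, we can make the moats of different scales disjoint.

\begin{lemma}[Disjoint Moats]\label{lem:moats}
Let $K=2^{10}$, and let $s_1,s_2,\dots$ be a finite sequence of positive numbers with $s_{n+1}\ge24Ks_n$. Let $X_n\subseteq Y_n$ be finite subsets of a normed space. Suppose the points of $Y_n$ are pairwise more than $s_n$ apart, and each point of $X_n$ has at least $C$ points of $Y_n$ within distance $Ks_n$. Then there are finite unions of intervals $A_{n,y}\subseteq[s_n/8,s_n/4]$, for $y\in Y_n$, such that the regions $\{z:d(y,z)\in A_{n,y}\}$ are pairwise disjoint and
\[\sum_{n,y}|A_{n,y}|\ge\frac1{16}\sum_ns_n|X_n|.\]
\end{lemma}

\begin{proof}
At each level $n$, choose a maximal set of \emph{centers} in $X_n$ that are pairwise more than $2Ks_n$ apart. The \emph{group} of a center initially consists of the points of $Y_n$ within distance $Ks_n$. Add each remaining point of $X_n$ to the group of a center within distance $2Ks_n$. The groups of level $n$ are disjoint, they cover $X_n$, and each has at least $C$ points. Points outside all groups get $A_{n,y}=\emptyset$.

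For a group $G$ of level $n$, let $E(G)$ be the closed ball of radius $3Ks_n$ about its center. For $y\in G$, let $b(n,y)\subseteq E(G)$ be the closed ball of radius $s_n/4$ about $y$.

Suppose $G'$ has level less than $n$ and $E(G')$ meets $b(n,y)$, where $y\in G$. The diameter of $E(G')$ is at most $s_n/4$. Hence $E(G')\subseteq E(G)$, and $E(G')$ meets no other ball $b(n,y')$. Call $(n,y)$ the \emph{parent} of $G'$ if $n$ is the least level at which this happens. Obtain $A_{n,y}$ from $[s_n/8,s_n/4]$ by deleting the interval $\{d(y,z):z\in E(G')\}$ for every $G'$ with parent $(n,y)$.

We claim that the region of $(n,y)$ avoids $E(G')$ for every group $G'$ of lower level. Otherwise, take a common point $z$, and take $G'$ of highest level below $n$ with $z\in E(G')$. Then $G'$ has a parent of level at most $n$. If that level were below $n$, the parent's group would contradict the choice of $G'$. So the parent is $(n,y)$, and $d(y,z)$ was deleted. This is a contradiction.

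Regions of the same level lie in disjoint balls, and each region lies in the ball $E(G)$ of its group. So the claim shows that all regions are disjoint. A group $G$ of level $n$ contributes $|G|s_n/8$ to the total width before deletions. It causes at most one deletion, of length at most $6Ks_n\le|G|s_n/16$, since $C\ge96K$. Summing over groups proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crowd}]
Fix $c$, $c'$, an offset $e\in\{-1,0,1\}$, and a residue class of scales modulo $15$. Call these data a \emph{family}. For $j$ in the class, let $X^j$ be the set of tokens in $X_j(c,c')$ that have a $c'$-crowd of scale $j+e$ within distance $500r_j$. Put $s^j=r_{j-1}$. Starting from $X^j$, greedily add tokens with $c_{j+e}=c'$ while keeping all distances above $s^j$. Call the resulting maximal set $Y^j$.

By (C2) and maximality, each member of a $c'$-crowd of scale $j+e$ has a point of $Y^j$ within distance $r_{j+e}+s^j\le2r_{j+e}$. Different members give different points. So each token of $X^j$ has $C$ points of $Y^j$ within distance $504r_j\le Ks^j$. As $2^{15}\ge24K$, Lemma~\ref{lem:moats} applies. Every $y\in Y^j$ has $\delta(y)\ge s^j$, so we obtain disjoint moats of total width at least $\sum_jr_j|X^j|/32$. Give them weight $\omega(c,c')$. Label a moat $c$ if its token is in $X^j$, and $c'$ otherwise.

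We apply \eqref{eq:dual} to all families together. Consider a point $z$ on an edge of load $\ell$.
\begin{itemize}
\item Moats with label at most $\ell$ come from families with $c\le\ell$ or $c'\le\ell$. Each family has at most one moat containing $z$. Their total weight is therefore at most $45\cdot2\cdot4\sum_{c\le\ell}f'(c)=O(f(\ell))$.
\item Fix one of the $2\ell$ tokens $y$. The distance $d(y,z)$ leaves at most two choices of $j$ for a moat of $y$ containing $z$. Given $j$ and $e$, such a moat has label $c=c_j(y)$ or label $c'=c_{j+e}(y)$. By the two conditions on $\omega$, those with label above $\ell$ have total weight $O(f'(\ell))$. Summing over $y$ gives $O(\ell f'(\ell))=O(f(\ell))$.
\end{itemize}
Thus \eqref{eq:dual} holds with $\beta=O(1)$, and the lemma follows.
\end{proof}

\section{Non-Oblivious Buy at Bulk}\label{sec:known}

We now prove Theorem~\ref{thm:known}. We may assume $f(1)>0$.

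\paragraph{Type assignment.}
Let $M_{i+1}$ be the least integer with $f(M_{i+1})\ge2f(M_i)$, or $\infty$ if there is none. Put $M_{-1}=0$ and $\phi_i=f(M_i)-f(M_{i-1})$, so that $f(M_i)\le2\phi_i$. Each anchor is its own site.

\paragraph{Routing.}
For each pair $(j,i)$, every anchor keeps a list with room for $2C$ anchors. Consider a link of scale $j$ and type $i$.
\begin{enumerate}
\item If $p$ is on the $(j,i)$-list of $q$, or that list has room to add it, put $p$ on the list and use the edge $pq$. The link is then \emph{direct}.
\item Otherwise use a graph $G_{j,i}$, built greedily as in~\cite{ADD}. Add the edge $pq$ to it unless $p$ and $q$ are already within $2L$ hops, and follow a path with the fewest hops.
\end{enumerate}

\subsection{Analysis}

For each $M$, buy the links of type $i$ if $M<M_{i+1}$, and rent them otherwise. Sum these bounds with the weights $\alpha_M$. Each edge used by links of type $i$ is then charged $\sum_{M<M_{i+1}}\alpha_MM\le2f(M_i)$ per unit length. Each such link is also charged its demand times its length times $\beta_i:=\sum_{M\ge M_{i+1}}\alpha_M$. Note that $\beta_i$ is nonincreasing in $i$, and that $\beta_i\le f'(c)$ for all $c<M_{i+1}$.

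\paragraph{Bounding the fixed cost.}
Let $n_{j,a}$ be the number of anchors of scale $j$ and type $a$. The graph $G_{j,i}$ has at most $4k<2^{L+1}$ vertices and girth more than $2L$, so it has at most five edges per vertex. Including the lists, the links of scale $j$ and type $i$ use $O(\sum_{a\ge i}(n_{j-1,a}+n_{j,a}))$ edges, each of length at most $70r_j$. Since $\sum_{i\le a}f(M_i)\le4\phi_a$, the fixed cost is $O(\sum_jr_j\sum_a\phi_an_{j,a})$.

By (A) and (C2), at least $n_{j,a}$ tokens have color $c$ at scale $j$, for every $c\le M_a$. Also $\phi_a$ is the sum of $f'(c)$ over $M_{a-1}<c\le M_a$. Therefore $\sum_a\phi_an_{j,a}\le\sum_xf'(c_j(x))$, and Lemma~\ref{lem:all} bounds the fixed cost by $O(L)\OPT_f$.

\paragraph{Bounding the incremental cost.}
Charge a link of scale $j$ and type $i$ equally to the $w$ tokens at its low end, at that end's scale $j_1\in\{j-1,j\}$. A token is charged at most twice per scale. Its color $c$ has some type $i'\le i$. A direct link charges it $O(r_{j_1}\beta_i)\le O(r_{j_1}f'(c))$, so by Lemma~\ref{lem:all} the direct links cost $O(L)\OPT_f$.

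Any other link charges the token $O(Lr_{j_1}\beta_{i'})$. In this case the full list of $q$ contains $C$ anchors of type $i$ and of one scale. By (A) they form an $M_i$-crowd, and it lies within distance $140r_j$ of the token. So the token belongs to $X_{j_1}(c,c')$ for all $c'\le M_{i'}$. For each color $c\le 2D$, of type $i'$, define
\[\omega(c,c')=\beta_{i'}f'(c')/\phi_{i'}\qquad\text{for }M_{i'-1}<c'\le M_{i'},\]
and let $\omega$ be zero elsewhere. The row sums are $\beta_{i'}\le f'(c)$. The sum of $\beta_{i'}$ over the colors of type $i'$ is at most $\sum_{c<M_{i'+1}}f'(c)\le2f(M_{i'})\le4\phi_{i'}$, so the column sums are at most $4f'(c')$. Lemma~\ref{lem:crowd} now bounds these charges by $O(L)\OPT_f$. This proves Theorem~\ref{thm:known}.

\section{Spanners for Chains}\label{sec:spanner}

Let $B=\lceil\sqrt L\rceil$ and fix $\rho>0$. In this section a \emph{port} is an object with a type in $\{0,\dots,L-1\}$ and a site in the metric. There are at most $2^{L+1}$ ports of each type. A \emph{chain} is a sequence of ports $v_0,\dots,v_u$, with $1\le u\le2B$, whose sites are pairwise within distance $\rho$. We require that in each \emph{step} $(v_\nu,v_{\nu+1})$ the type increases by $0$, $1$ or $B$. An edge between ports stands for the edge between their sites.

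\begin{lemma}[Chain Spanner]\label{lem:chain}
There is a deterministic online algorithm that, for each arriving chain, returns a walk from $v_0$ to $v_u$, with the following properties.
\begin{enumerate}
\item[(a)] Each walk has length $O(L\rho)$.
\item[(b)] Fix any $m$, and call a step \emph{high} if its first port has type at least $m$. Suppose at most $N$ ports of each type occur in high steps. Then the union of the walks of the chains with $\type(v_0)\ge m$ has length $O(LN\rho)$.
\end{enumerate}
\end{lemma}

\subsection{The Algorithm}

For each pair of types $a,b$ with $b-a\in\{0,1,B\}$, keep a graph $H_{a,b}$. Its vertices are the ports that have occurred in steps from type $a$ to type $b$. A vertex is \emph{rich} in one of these graphs if at least $2^B$ vertices are within $B$ hops of it.

Process each step $(v,v')$ of a new chain in its own graph, as follows.
\begin{enumerate}
\item If $v$ and $v'$ are within $2B$ hops, serve the step by such a path.
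\item Otherwise, if one of them is not rich, add the edge $vv'$ and serve the step by it.
\item Otherwise the step is \emph{blocked}.
\end{enumerate}
If no step is blocked, return the concatenated paths.

To handle blocked steps, each graph has \emph{leaders}, which own disjoint sets of vertices. When a rich vertex $v$ needs a leader, consider the vertices within $B$ hops of it. If one of them is owned, use its owner. Otherwise $v$ becomes a leader and owns all of them. Either way, $v$ is within $2B$ hops of its leader.

Let $v$ be the first port of the first blocked step, in graph $H$. Let $v'$ be the second port of the last blocked step, in graph $H'$. Find their leaders $\lambda$ in $H$ and $\lambda'$ in $H'$. For each pair $(H,H')$ we keep a \emph{leader graph}, and we add the edge $\lambda\lambda'$ to it unless $\lambda$ and $\lambda'$ are already within $4B$ hops there. The walk follows the served steps up to $v$, goes to $\lambda$ in $H$, to $\lambda'$ in the leader graph, and to $v'$ in $H'$, each time with the fewest hops. It then follows the remaining steps.

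\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Edges of the graphs $H_{a,b}$ have length at most $\rho$, and edges of leader graphs have length at most $(4B+1)\rho$. A walk uses $O(B^2)$ edges of the first kind and at most $4B$ of the second. This proves (a).

Next we show that every vertex set $S$ of $H_{a,b}$ spans at most $3|S|$ edges. Consider the first insertion that violates this, for some set $S$ containing both ends of the new edge. Just before the insertion, $S$ spans exactly $3|S|$ edges and all its subsets obey the bound. So the subgraph induced by $S$ has minimum degree at least $3$. The girth of $H_{a,b}$ exceeds $2B+1$, so every vertex of $S$ is rich. But then the edge would not have been added.

A chain with $\type(v_0)\ge m$ uses only graphs $H_{a,b}$ with $a\ge m$, and their leader graphs. There are at most $3L$ such graphs $H_{a,b}$, each with at most $2N$ vertices. Their edges have total length $O(LN\rho)$.

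There are $O(L^2)$ relevant leader graphs. Each has $n\le4N/2^B$ vertices and girth more than $4B$. Since also $n\le2^{L+3}$, the Moore bound gives it $O(n2^{B/2})$ edges. So the leader graphs have total length $O(L^2N2^{-B/2}B\rho)$. This is $O(LN\rho)$, because $LB\le B^3=O(2^{B/2})$.
\end{proof}

\section{Deterministic Oblivious Buy at Bulk}\label{sec:obl}

In this section we prove Theorem~\ref{thm:obl}. We use the thresholds $M_i=2^i$. Since $2D<2^L$, all types lie in $\{0,\dots,L-1\}$.

\subsection{The Algorithm}

\paragraph{Hubs.}
Some anchors are \emph{hubs}. A hub is \emph{live} until it \emph{expires}. When a scale-$j$ anchor $q$ is created, we choose its site $h(q)$ as follows, considering only hubs of scale $j$.
\begin{enumerate}
\item If a live hub is within distance $4r_j$ of $q$, let $h(q)$ be such a hub.
\item Otherwise $q$ becomes a live hub and $h(q)=q$. Then every live hub with at least $C$ younger live hubs within distance $16r_j$ expires. These expirations are simultaneous.
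\end{enumerate}
An expired hub remains the site of the anchors that already chose it. Hubs that are live at the same time are more than $4r_j$ apart.

\paragraph{Relays.}
When $q$ is created, it also chooses a \emph{relay} of scale $j$ and type $a$ for each $a<\type(q)$. It takes an existing one within distance $16r_j$ if possible, and otherwise creates one at its own location. A relay is its own site. Anchors and relays are the \emph{ports}. For each $j$, every port keeps a \emph{$j$-list} with room for $2C^2$ hubs.

\paragraph{Routing.}
Consider a link of scale $j$ with anchors $p$ and $q$. If $p=q$ there is nothing to do, and we call the link direct. Otherwise:
\begin{enumerate}
\item Form a chain $v_0=p,v_1,\dots,v_n=q$ whose inner ports are relays chosen by $q$. Raise the type by $B$ as long as this does not overshoot $\type(q)$, and then by $1$. If $\type(p)=\type(q)$, take $n=1$. In all cases $n\le2B$.
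\item Offer $h(q)$ to $v_0,\dots,v_{n-1}$ in turn. A port \emph{accepts} if $h(q)$ is on its $j$-list or there is room to add it, and then puts $h(q)$ on the list. Otherwise it \emph{refuses}. Stop at the first acceptance, by $v_u$ say. If all refuse, put $u=n$.
\item If $u>0$, travel from the site of $v_0$ to the site of $v_u$ using Lemma~\ref{lem:chain}. We run one copy of that algorithm for each $j$, with $\rho=70r_j$.
\item If $u<n$, finish with the \emph{list edge} from the site of $v_u$ to $h(q)$.
\end{enumerate}
The link is \emph{direct} if $u=0$.

By \S\ref{sec:links}, the heads, ports and sites of the link are pairwise within distance $70r_j$. A head creates at most one port of each type at each scale. So the copy for scale $j$ sees at most $4k<2^{L+1}$ ports of each type, as Lemma~\ref{lem:chain} requires.

\subsection{Analysis}

We first show that, away from crowds, the anchors of all sufficiently high types share few hubs.

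\begin{lemma}[Few Hubs]\label{lem:hubs}
Let $Q$ be a set of scale-$j$ anchors of type at least $i$ that use at least $C^2$ distinct hubs as sites. Then there is a $2^i$-crowd of scale $j$, each member of which is within distance $20r_j$ of $Q$.
\end{lemma}

\begin{proof}
Suppose there is no such crowd. First consider the hubs of type at least $i$ used by $Q$. If one of them expired, it had $C$ younger live hubs within distance $16r_j$. By (A) these have larger types, so they form a crowd of the excluded kind. Hence all these hubs are live at the end. They are pairwise more than $4r_j$ apart, so there are at most $C-1$ of them.

Now consider the hubs of type less than $i$. A maximal subset of $Q$ with distances above $4r_j$ has at most $C-1$ points. So $Q$ splits into at most $C-1$ parts of diameter at most $8r_j$. Fix a part, and let $q_1$ be its oldest anchor. A hub of type less than $i$ used by the part is within distance $12r_j$ of $q_1$, so by (A) it is older than $q_1$. It was live when it was chosen, and hence it was live just before $q_1$ was created. These hubs are pairwise within distance $16r_j$, and at that moment the oldest of them had not expired. So there are at most $C$ of them.

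In total $Q$ uses at most $(C-1)+(C-1)C<C^2$ hubs, a contradiction.
\end{proof}

Call a link of scale $j$ \emph{$a$-crowded} if a $2^a$-crowd of scale $j-1$ or $j$ lies within distance $160r_j$ of its anchor $p$. An $a$-crowded link is $a'$-crowded for all $a'\le a$.

\begin{lemma}\label{lem:refuse}
If a port of type $a$ refuses while a link is being routed, the link is $a$-crowded.
\end{lemma}

\begin{proof}
The port's $j$-list contains $C^2$ hubs of one scale, $j-1$ or $j$. Each is the site of an anchor of type at least $a$ within distance $70r_j$ of the port. The port is within distance $70r_j$ of $p$. Apply Lemma~\ref{lem:hubs} to these anchors.
\end{proof}

By \eqref{eq:basis}, it suffices to prove ratio $O(L)$ for each $g_M$. At the loss of a factor of two, we may assume $M=2^m$. We rent the links of type less than $m$ and buy the others. Let
\[S_j=\{x:c_j(x)\le M\},\qquad T_j=\bigcup_{c\le M}X_j(c,\lceil c/2\rceil).\]
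Apply Lemmas~\ref{lem:all} and~\ref{lem:crowd} to $g_M$, with $\omega(c,\lceil c/2\rceil)=1$ for $c\le M$ and $\omega=0$ elsewhere. This gives
\begin{equation}\label{eq:budget}
\Phi:=\sum_jr_j\bigl(|S_j|+L|T_j|\bigr)\le O(L)\OPT_M.
\end{equation}

\begin{lemma}[Rent Cost]\label{lem:rent}
The links of type less than $m$ have total rent cost $O(\Phi)$.
\end{lemma}

\begin{proof}
Charge a link of scale $j$ and type $i<m$ equally to the $w$ tokens at its low end, at that end's scale $j_1\in\{j-1,j\}$. Each token is charged at most twice per scale. These tokens have colors $c<2^{i+1}\le M$, so they lie in $S_{j_1}$. If the link is direct, each is charged $O(r_{j_1})$.

Otherwise each is charged $O(Lr_{j_1})$, by Lemma~\ref{lem:chain}(a). In this case $p$ refused, so the link is $i$-crowded. The crowd is within distance $176r_j\le352r_{j_1}$ of the tokens, and $\lceil c/2\rceil\le2^i$. So the tokens lie in $T_{j_1}$.
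\end{proof}

\begin{lemma}[Buy Cost]\label{lem:buy}
The edges used by links of type at least $m$ have total length $O(\Phi/M)$.
\end{lemma}

\begin{proof}
Fix a scale $j$ and let $j_1\in\{j-1,j\}$. Let $Z$ be any set of scale-$j_1$ ports of type at least $m$ that are pairwise more than $4r_{j_1}$ apart. Each is located at a token with $c_{j_1}\ge M$. By (C2), it has \emph{witness} tokens of colors $1,\dots,M$ within distance $r_{j_1}$, and different ports have different witnesses. Hence
\begin{equation}\label{eq:witS}
|Z|\le|S_{j_1}|/M.
\end{equation}
Suppose, in addition, that every port of $Z$ belongs to the chain of some $m$-crowded link of scale $j$. Then each witness has an $M$-crowd of scale $j-1$ or $j$ within distance $230r_j+r_{j_1}\le500r_{j_1}$. So
\begin{equation}\label{eq:witT}
|Z|\le|T_{j_1}|/M.
\end{equation}
We now divide the scale-$j$ links of type at least $m$ into two classes.

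\emph{Links that are not $m$-crowded.} By Lemma~\ref{lem:refuse} these are direct, so each uses one edge between two hubs. For each $j_1$, take their anchors $p$ of scale $j_1$, and choose a maximal subset $Z$ with distances above $4r_{j_1}$. Assign each of the corresponding links to a point $z\in Z$ within distance $4r_{j_1}$ of its anchor $p$.

All anchors of the links assigned to $z$ have type at least $m$ and lie within distance $74r_j$ of $z$. They use fewer than $C^2$ hubs of each scale. Indeed, otherwise Lemma~\ref{lem:hubs} would give an $M$-crowd within distance $94r_j$ of $z$, whereas $z$ is the anchor $p$ of a link that is not $m$-crowded. So these links use $O(1)$ distinct edges. By \eqref{eq:witS}, the edges of this class have total length $O(r_j(|S_{j-1}|+|S_j|)/M)$.

\emph{Links that are $m$-crowded.} Anchors of one scale and type are more than $16r_{j_1}$ apart, and so are relays of one scale and type. By \eqref{eq:witT}, for each $a\ge m$ at most
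\[N=2(|T_{j-1}|+|T_j|)/M\]
ports of type $a$ belong to chains of $m$-crowded links of scale $j$. This count includes links of every type. Each port has at most $2C^2$ list edges for scale $j$, so the list edges of this class have total length $O(LNr_j)$.

A step is passed to the chain spanner only after its first port has refused. By Lemma~\ref{lem:refuse}, every high step therefore comes from an $m$-crowded link. So the hypothesis of Lemma~\ref{lem:chain}(b) holds with this $N$, and the spanner edges also have total length $O(LNr_j)$.

Summing both classes over $j$ gives $O(\Phi/M)$.
\end{proof}

The access edges cost $O(\OPT_M)$. Together with Lemmas~\ref{lem:rent} and~\ref{lem:buy} and inequality \eqref{eq:budget}, this gives $\cost_{g_M}(P)\le O(L)\OPT_M$ for every $M$. This proves Theorem~\ref{thm:obl}.

\section{A Lower Bound for Large Demands}\label{sec:lb}

We prove Theorem~\ref{thm:lb}. Let $h=\lfloor\varepsilon\log k/\log\log k\rfloor$ for a small constant $\varepsilon>0$.

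\subsection{The Construction}

\paragraph{The gadget.}
By the theorem of Erd\H{o}s and Sachs~\cite{ES}, there is a $2h^2$-regular graph of girth more than $5h$ on a set $V$ of $n=h^{O(h)}$ vertices. By Petersen's theorem, a regular graph of even degree splits into $2$-factors. Orienting their cycles gives permutations $\sigma_1,\dots,\sigma_{h^2}$ of $V$.

Let $\Gamma$ be the graph on $V\times\{0,\dots,h\}$ that joins $(x,i)$ to $(\sigma_a(x),i+1)$ for all $x$, all $a$ and all $i<h$. The projection to $V$ is injective on each neighborhood, so $\Gamma$ also has girth more than $5h$. Following one permutation from layer $0$ to layer $h$ gives a path, which we call a \emph{track}. The $N=nh^2$ tracks are edge-disjoint. The $n$ tracks of $\sigma_1$ cover all vertices.

To attach a gadget to an edge $uv$ of length $\ell$, add a copy of $\Gamma$ with edge lengths $\ell/(3h)$. Join $u$ to all of layer $0$, and $v$ to all of layer $h$, by edges of length $\ell/3$. Distances between existing vertices do not change.

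\paragraph{The requests.}
Start with a path $\pi_0$ consisting of one edge of length $1$, with the sink at one end. There are up to $h$ stages. Stage $j$ attaches a gadget to every edge of $\pi_{j-1}$, and we may reveal the new vertices at once. \emph{Batch} $(j,b)$ requests a route to the sink from every vertex on track $b$ of every new gadget.

We present the batches $b=1,\dots,b_j$, for a value $b_j\le N$ chosen below. Then $\pi_j$ is obtained by replacing each edge $uv$ of $\pi_{j-1}$ with the path from $u$ to $v$ along track $b_j$. The path $\pi_j$ has length $1$ and contains all vertices of $\pi_{j-1}$. Every vertex is within distance $1$ of the sink. There are at most $N(h+2)^h\le k$ requests if $\varepsilon$ is small.

Each request of batch $(j,b)$ has demand $k^{e(j,b)}$, where
\[e(j,b)=\sum_{i<j}(b_i-1)(N+1)^{h-i}+b\,(N+1)^{h-j}.\]
So demands increase within a stage. All exponents of later stages lie strictly between $e(j,b_j-1)$ and $e(j,b_j)$.

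\subsection{Analysis}

Replace each metric edge used by the algorithm with its \emph{trace}, a fixed shortest path in the graph of the first stage that contains both its endpoints. Let $F_{j,b}$ be the set of edges that are used by batch $(j,b)$ and have an endpoint created in stage $j$. Let $U_{j,b}$ be the union of their traces. The traced routes of the batch use edges of the new gadgets only within $U_{j,b}$.

The copies of track $b$ in the new gadgets have total length $1/3$. Let $\mu_{j,b}$ be the length of their edges that are missing from $U_{j,b}$.

\begin{lemma}\label{lem:miss}
The edges of $F_{j,b}$ have total length at least $h\mu_{j,b}$.
\end{lemma}

\begin{proof}
Consider one gadget, with track edges of length $\eta$, in which $a$ edges of track $b$ are missing. By the girth bound, the vertices of $\Gamma$ within $h$ hops of the track induce a tree. Removing the missing edges splits it into $a+1$ subtrees, each containing a requested vertex.

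The traced route of that vertex must leave its subtree, and cannot do so by a missing edge. So it either reaches a vertex $h$ hops from the track within the subtree, or takes an edge of length $h\eta$ from the subtree to $u$ or $v$. Each subtree thus accounts for its own length $h\eta$ in $U_{j,b}$. Sum over the gadgets, and note that $F_{j,b}$ is at least as long as $U_{j,b}$.
\end{proof}

In stage $j$, consider the distribution of the algorithm's response to all $N$ batches. If $\E\mu_{j,b}\ge1/6$ for some $b$, let $b_j$ be such a value. Otherwise present all $N$ batches and end the input. These choices do not depend on the outcomes of the algorithm's coins.

\emph{Case 1: the input ends in this way in stage $j$.} Take $f=g_M$ with $M=k^{e(j,1)}$. Every edge of $\bigcup_bF_{j,b}$ has load at least $M$. The tracks are edge-disjoint, so the expected length of this union is at least $N/6$.

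For the optimum, buy $\pi_{j-1}$, and buy the $n$ tracks of $\sigma_1$ in every new gadget together with their end edges. This has length $n+1$. It serves all of stage $j$ and the last batch of each earlier stage. Every other request has demand at most $M/k$, and renting all of them costs at most $M$. The ratio is at least $N/(6(n+2))=\Omega(h^2)$.

\emph{Case 2: $\E\mu_{j,b_j}\ge1/6$ in all $h$ stages.} Take $f=g_M$ with $M=k^{e(h,b_h)}$. The sets $F_{j,b_j}$ are pairwise disjoint, and all their edges have load at least $M$. By Lemma~\ref{lem:miss}, the expected cost is at least $Mh^2/6$.

For the optimum, buying $\pi_h$ costs $M$ and serves the last batch of every stage. Every other request has demand at most $M/k$, so renting them costs at most $M$. The ratio is again $\Omega(h^2)$. This proves Theorem~\ref{thm:lb}.

\section{Conclusions}

The competitive ratio of online uniform buy-at-bulk is $\Theta(\log k)$ if $f$ is known or if the demands are polynomially bounded. We have not determined the oblivious ratio for larger demands. Theorem~\ref{thm:obl} gives $O(\log D)$, while Theorem~\ref{thm:lb} uses doubly exponential demands. Is $O(\log k+\log\log D)$ achievable? We have also made no attempt to reduce the constants, which are large.

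\begin{thebibliography}{99}\small
\bibitem{AKR} A. Agrawal, P. Klein and R. Ravi. When trees collide: an approximation algorithm for the generalized Steiner problem on networks. \emph{SIAM J. Comput.}, 1995.
\bibitem{ADD} I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph and J. Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 1993.
\bibitem{AA} B. Awerbuch and Y. Azar. Buy-at-bulk network design. \emph{FOCS}, 1997.
\bibitem{AAB} B. Awerbuch, Y. Azar and Y. Bartal. On-line generalized Steiner problem. \emph{Theoret. Comput. Sci.}, 2004.
\bibitem{BFU} Y. Bartal, O. N. Fandina and S. W. Umboh. Online probabilistic metric embedding: a general framework for bypassing inherent bounds. \emph{SODA}, 2020; arXiv:2408.16298.
\bibitem{BP} U. Ben-Levy and M. Parter. New $(\alpha,\beta)$ spanners and hopsets. \emph{SODA}, 2020.
\bibitem{BC} P. Berman and C. Coulston. On-line algorithms for Steiner tree problems. \emph{STOC}, 1997.
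\bibitem{Bol} B. Bollob\'as. \emph{Extremal Graph Theory}. Dover, 2004.
\bibitem{CW} S. Chechik and C. Wulff-Nilsen. Near-optimal light spanners. \emph{SODA}, 2016.
\bibitem{CH} C. Coester and Y. Huang. Online monotone metric embeddings. \emph{ICALP}, 2026; arXiv:2604.27059.
\bibitem{ES} P. Erd\H{o}s and H. Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss. Z. Univ. Halle}, 1963.
\bibitem{FRT} J. Fakcharoenphol, S. Rao and K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.}, 2004.
\bibitem{GE} A. Goel and D. Estrin. Simultaneous optimization for concave costs: single sink aggregation or single source buy-at-bulk. \emph{Algorithmica}, 2005.
\bibitem{GP} A. Goel and I. Post. One tree suffices: a simultaneous $O(1)$-approximation for single-sink buy-at-bulk. \emph{Theory Comput.}, 2012.
\bibitem{GW} M. Goemans and D. Williamson. A general approximation technique for constrained forest problems. \emph{SIAM J. Comput.}, 1995.
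\bibitem{GHR} A. Gupta, M. Hajiaghayi and H. R\"acke. Oblivious network design. \emph{SODA}, 2006.
\bibitem{GRTU} A. Gupta, R. Ravi, K. Talwar and S. W. Umboh. LAST but not least: online spanners for buy-at-bulk. \emph{SODA}, 2017; arXiv:1611.00052.
\bibitem{IW} M. Imase and B. Waxman. Dynamic Steiner tree problem. \emph{SIAM J. Discrete Math.}, 1991.
\bibitem{PT} E. Popova and E. Tzalik. New greedy spanners and applications. arXiv:2603.17085, 2026.
\bibitem{Schul} R. Schul. Subsets of rectifiable curves in Hilbert space---the analyst's TSP. \emph{J. Anal. Math.}, 2007.
\bibitem{Umboh} S. Umboh. Online network design algorithms via hierarchical decompositions. \emph{SODA}, 2015.
\end{thebibliography}

\end{document}
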